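\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\normalfont(\roman*)}}

\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Operator ideals on Tsirelson and Schreier spaces]{The closed operator ideals on Tsirelson's space and the maximal operator ideals on higher-order Schreier spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the closed ideals of the Banach algebra $\B(T)$ of bounded operators on Tsirelson's space. Every closed ideal is generated by the basis projections that it contains. The non-zero closed ideals correspond bijectively to the families of subsets of~$\N$ which are closed under finite unions and downward closed for an explicit combinatorial preorder. We also compute, up to a universal constant, the distance from an operator to any of these ideals.

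In addition, we describe all the maximal ideals of $\B(X)$ when $X$ is either~$T$ or the Schreier space of a finite order $n\ge2$. For these spaces, this answers a question of Beanland, Kania and Laustsen.
\end{abstract}
\maketitle

\section{Introduction and statement of main results}
\noindent
Let $X$ be a real or complex Banach space with a normalized, $1$-unconditional basis $(b_j)_{j\in\N}$ and coordinate functionals $(b_j^*)$. Every set $N\subseteq\N$ determines a basis projection $P_N\in\B(X)$. Beanland, Kania and Laustsen~\cite{BKL} call the closed ideal generated by a single non-zero~$P_N$ \emph{spatial}. When $X$ is Tsirelson's space~$T$ or a Schreier space $X[\Sch_n]$ of finite order, they constructed many uncountable chains of spatial ideals and deduced that $\B(X)$ has at least continuum many maximal ideals \cite[Theorem~1.1]{BKL}. They asked whether any of the maximal ideals can be described explicitly \cite[Section~5]{BKL}.

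For Tsirelson's space, we shall determine \emph{all} the closed ideals. The answer is phrased in terms of the Schreier families $\Sch_k$, which are recalled in Section~\ref{sec:prelim}. By a \emph{gap} of a set $N\subseteq\N$ we mean any finite interval of~$\N$, possibly empty, which is disjoint from~$N$. For $M,N\subseteq\N$, we write
\[ M\preceq N\quad\text{if there is $k\in\N$ such that $(M\cap J)\setminus\{1\}\in\Sch_k$ for every gap $J$ of $N$.} \]
A non-empty family $\mathcal I$ of subsets of~$\N$ is \emph{saturated} if it is closed under finite unions and $M\in\mathcal I$ whenever $M\preceq N\in\mathcal I$. For an ideal~$\mathscr I$ and an operator~$S$, set
\[ \Sigma(\mathscr I)=\{N\subseteq\N: P_N\in\mathscr I\},\qquad
\nu_N(S)=\sup\{\|P_JSP_J\|: J\text{ is a gap of }N\}. \]

\begin{theorem}\label{thm:T}
\begin{enumerate}
\item The map $\Sigma$ is an order isomorphism from the lattice of non-zero closed ideals of $\B(T)$ onto the lattice of saturated families.
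\item Every non-zero closed ideal of $\B(T)$ is the closure of the union of the spatial ideals that it contains.
\item There is a constant $C_T$ such that, for every non-zero closed ideal~$\mathscr I$ of~$\B(T)$,
\[ \inf_{N\in\Sigma(\mathscr I)}\nu_N(S)\le\dist(S,\mathscr I)\le C_T\inf_{N\in\Sigma(\mathscr I)}\nu_N(S)\qquad(S\in\B(T)). \]
\end{enumerate}
\end{theorem}

Thus the closed ideals of $\B(T)$ are $\{0\}$ and the sets $\{S:\inf_{N\in\mathcal I}\nu_N(S)=0\}$ with $\mathcal I$ saturated, and this list has no repetitions.

\begin{corollary}\label{cor:T}
\begin{enumerate}
\item The sum of two closed ideals of $\B(T)$ is closed, and the lattice of closed ideals is distributive.
\item The quotient of $\B(T)$ by any proper closed ideal is semisimple.
\item $\B(T)$ has exactly $2^{\mathfrak c}$ maximal ideals. If $\mathscr M$ is one of them and $S\notin\mathscr M$, then $I-VSU\in\mathscr M$ for some $U,V\in\B(T)$.
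\item For every infinite-dimensional complemented subspace~$Y$ of~$T$, there is $N\subseteq\N$ such that each of $Y$ and $P_N(T)$ is isomorphic to a complemented subspace of the other. If $Y\cong Y\oplus Y$, then $Y\cong P_N(T)$.
\end{enumerate}
\end{corollary}

Theorem~\ref{thm:T}(ii) fails for the Schreier spaces, because they carry strictly singular operators that are not compact \cite[Theorem~1.2]{BKL}. Nevertheless, for $n\ge2$ the basis projections determine their maximal ideals. Call a set $N\subseteq\N$ \emph{thin} if:
\begin{itemize}
\item $\N\not\preceq N$, in the case $X=T$;
\item $\liminf_{k\to\infty}|N\cap[1,k]|/k=0$, in the case $X=X[\Sch_n]$.
\end{itemize}
A \emph{thin system} is a non-empty family of thin sets which is closed under finite unions.

\begin{theorem}\label{thm:max}
Let $X=T$, or $X=X[\Sch_n]$ for an integer $n\ge2$. For a thin system~$\mathcal M$ which is maximal with respect to inclusion, set
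\[ \mathscr M_{\mathcal M}=\bigl\{S\in\B(X): \{j:|\langle VSUb_j,b_j^*\rangle|\ge1\}\in\mathcal M\text{ for all }U,V\in\B(X)\bigr\}. \]
Then $\mathcal M\mapsto\mathscr M_{\mathcal M}$ is a bijection from the maximal thin systems onto the maximal ideals of~$\B(X)$, and its inverse is~$\Sigma$.
\end{theorem}

We have not been able to decide whether Theorem~\ref{thm:max} holds for $n=1$.

Section~\ref{sec:prelim} reduces Theorem~\ref{thm:max} to a statement about operators with large diagonal and proves a lemma which is needed for both kinds of spaces. Section~\ref{sec:T} treats Tsirelson's space and Section~\ref{sec:S} the Schreier spaces. Two open questions appear in Section~\ref{sec:Q}. Before that, we compare our results with earlier work.\medskip

The closed ideals of $\B(X)$ have been classified for rather few separable spaces. They include $\ell_2$~\cite{Calkin}, $c_0$ and $\ell_p$~\cite{GMF}, the space $(\bigoplus_k\ell_2^k)_{c_0}$~\cite{LLR}, and spaces designed to have few operators, such as that of Argyros and Haydon~\cite{AH}. As in~\cite{LLR}, our strategy is to reduce an operator to block-diagonal form and then measure its distance to an ideal on the blocks.

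The work that followed~\cite{BKL} has mainly concerned the number of closed ideals. Johnson showed that $\B(T)$ has $2^{\mathfrak c}$ of them. His argument is presented by Chu and Schlumprecht~\cite{ChS}, who extend it to the Tsirelson spaces of higher order. Manoussakis and Pelczar-Barwacz~\cite{MP} found $2^{\mathfrak c}$ closed ideals of strictly singular operators on each $X[\Sch_n]$. Laustsen and Smith~\cite{LS} obtained $2^{\mathfrak c}$ closed ideals and at least continuum many maximal ideals for the Baernstein spaces and the $p$-convexified Schreier spaces. These results exhibit large families of ideals, but they do not identify an arbitrary closed or maximal ideal.

Our treatment of~$T$ rests on the blocking theorem of Casazza, Johnson and Tzafriri~\cite{CJT} and on the local $\ell_1$-structure found by Johnson~\cite{J} and by Casazza and Odell~\cite{CO}. The criterion for one spatial ideal of~$\B(T)$ to contain another is in \cite[Corollary~3.2]{BKL}. For subspaces with an unconditional basis, Corollary~\ref{cor:T}(iv) is due to Casazza and Kalton~\cite{CK}. Operators with large diagonal were studied systematically in \cite{LLM,LMMS}. In the terminology of~\cite{LMMS}, Proposition~\ref{prop:lower} shows in particular that every subsequence of the unit vector basis of~$T$ has the factorization property.

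\section{Preliminaries, including a reduction of Theorem~\ref{thm:max}}\label{sec:prelim}
\noindent
All intervals are intervals of~$\N$, and $E<F$ means that $\max E<\min F$. For an infinite set $N=\{n_1<n_2<\cdots\}$ and $F\subseteq\N$, we put $N(F)=\{n_j:j\in F\}$.

The Schreier families~\cite{AA} are defined recursively. The family $\Sch_0$ consists of the sets with at most one element. The family $\Sch_{n+1}$ consists of~$\emptyset$ and the unions of non-empty sets $E_1<\dots<E_k$ in~$\Sch_n$ with $k\le\min E_1$. These families increase with~$n$. They are closed under taking subsets and under \emph{spreading}, that is, moving elements to the right. No $\Sch_n$ contains all the initial segments of an infinite set. We write $\tau_n(F)$ for the least number of successive $\Sch_n$-sets whose union is the finite set~$F$; then $F$ contains $\tau_n(F)-1$ successive maximal $\Sch_n$-sets. The space $X[\Sch_n]$ is the completion of~$c_{00}$ in the norm
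\[ \|x\|_{\Sch_n}=\max\{\|P_Fx\|_1:F\in\Sch_n\}, \]
where $\|\cdot\|_1$ is the $\ell_1$-norm. The intervals $[2^ia,2^{i+1}a)$ for $0\le i<a$ belong to~$\Sch_1$, so
\begin{equation}\label{eq:S2}
[a,2^a)\in\Sch_2\qquad(a\in\N).
\end{equation}
Two partitions of~$\N$ are fixed throughout:
\[ D_l=[2^l,2^{l+1})\quad(l\ge0),\qquad B_i=[c_i,c_{i+1})\quad(i\ge1),\qquad\text{where } c_1=1,\ c_{i+1}=2^{c_i^2}. \]
Each $B_i$ is a union of sets~$D_l$. Since $c_i^2\le2^{c_i}$, it is also a union of two $\Sch_2$-sets by~\eqref{eq:S2}.

Let $X$ be as in the introduction. We write $X_N=P_N(X)$, and for finite~$F$ we set
\[ \sigma(F)=\sup\{\|P_Fx\|_1: x\in X,\ \|x\|\le1\}. \]
This function is monotone and subadditive. The matrix of $S\in\B(X)$ has the entries $S(p,q)=\langle Sb_q,b_p^*\rangle$, and $S$ has \emph{large diagonal on}~$N$ if $\inf_{j\in N}|S(j,j)|>0$. We say that $R$ \emph{factors through}~$S$ if $R=VSU$ for some operators $U$ and~$V$. The algebraic two-sided ideal generated by~$S$ is denoted by~$\langle S\rangle$.

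We use two standard facts without further mention. Every non-zero closed ideal of~$\B(X)$ contains the compact operators. An idempotent which lies in the closure of an ideal lies in the ideal itself (see \cite[Lemma~2.1]{BKL}).

The following lemma will be proved in Section~\ref{sec:T} for~$T$ and in Section~\ref{sec:S} for $X[\Sch_n]$.

\begin{lemma}\label{lem:key}
Let $X=T$, or $X=X[\Sch_n]$ for an integer $n\ge2$, and let $N\subseteq\N$.
\begin{enumerate}
\item If $N$ is thin, then $\langle P_N\rangle\ne\B(X)$.
\item If $N$ is not thin and $S\in\B(X)$ has large diagonal on~$N$, then $\langle S\rangle=\B(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~{\normalfont\ref{thm:max}}, assuming Lemma~{\normalfont\ref{lem:key}}]
Put $L(S)=\{j:|S(j,j)|\ge1\}$. For an ideal~$\mathscr I$, let $\Lambda(\mathscr I)$ consist of the subsets of the sets $L(S)$ with $S\in\mathscr I$. If $M\subseteq L(S)$ and $N\subseteq L(S')$, then $M\cup N\subseteq L(P_MS+P_{N\setminus M}S')$. Hence, by Lemma~\ref{lem:key}(ii), $\Lambda(\mathscr I)$ is a thin system whenever $\mathscr I$ is proper.

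Let $\mathcal M$ be a maximal thin system. Subsets of thin sets are thin, so $\mathcal M$ is closed under taking subsets. Since $L(S+S')\subseteq L(2S)\cup L(2S')$, the set $\mathscr M_{\mathcal M}$ is an ideal. It is proper because $\N$ is not thin. For any ideal~$\mathscr I$, the definitions give
\begin{equation}\label{eq:Lambda}
\mathscr I\subseteq\mathscr M_{\mathcal M}\quad\Longleftrightarrow\quad\Lambda(\mathscr I)\subseteq\mathcal M.
\end{equation}
The directed union $\mathscr I_0=\bigcup_{N\in\mathcal M}\langle P_N\rangle$ is a proper ideal by Lemma~\ref{lem:key}(i). If $\mathscr I$ is a proper ideal containing~$\mathscr I_0$, then $\mathcal M\subseteq\Sigma(\mathscr I)\subseteq\Lambda(\mathscr I)$, and these three families are equal by maximality. By~\eqref{eq:Lambda}, $\mathscr M_{\mathcal M}$ is therefore the largest proper ideal containing~$\mathscr I_0$. In particular it is maximal, and $\Sigma(\mathscr M_{\mathcal M})=\mathcal M$.

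Conversely, let $\mathscr M$ be a maximal ideal. By Zorn's Lemma, $\Lambda(\mathscr M)$ is contained in a maximal thin system~$\mathcal M$, and then $\mathscr M=\mathscr M_{\mathcal M}$ by~\eqref{eq:Lambda}.
\end{proof}

The next lemma makes an operator with large diagonal block-tridiagonal. Passing to differences of basis vectors chosen by the pigeonhole principle is a familiar device (see for instance~\cite{Le}). What matters here is that a fixed proportion of the basis survives.

\begin{lemma}\label{lem:pair}
Let $X$ have a normalized, $1$-unconditional basis $(b_j)$ such that:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $\sup_l\sigma(D_l)<\infty$;
\item $b_j\mapsto b_{\pi(j)}$ extends to an operator whenever $\pi$ is a permutation of~$\N$ which leaves every~$D_l$ invariant.
\end{enumerate}
Suppose that $S\in\B(X)$ has large diagonal on~$\N$. Then there are a set $E\subseteq\N$, operators $U,V\in\B(X)$ and a compact operator~$K$ such that, with $R=VSU-K$:
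\begin{enumerate}
\item $|E\cap D_l|\ge2^{l-2}$ for all large~$l$;
\item $R(p,p)=1$ for $p\in E$;
\item $P_{B_h}RP_{B_i}=0$ whenever $|h-i|\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
After multiplying $S$ by a diagonal operator, we may suppose that $S(j,j)=1$ for all~$j$. With $C=\|S\|\sup_l\sigma(D_l)\ge1$, we have
\begin{equation}\label{eq:col}
\sum_{q\in D_l}|S(q,p)|\le C\qquad(p\in\N,\ l\ge0).
\end{equation}
Fix a large~$l$ and put $m=\lfloor2\sqrt l\rfloor$. By~\eqref{eq:col}, at least three quarters of the points $q\in D_l$ satisfy $\max_{p\le m}|S(q,p)|\le4Cm2^{-l}$. A disc of radius $\rho\ge\delta$ splits into at most $(4\rho/\delta)^2$ sets of diameter at most~$\delta$. Hence we can divide these points into at most
\[ (4Cl^3)^{2m}(16Cml^3)^{2m}=o(2^l) \]
classes such that, for $q$ and $q'$ in the same class,
\begin{equation}\label{eq:class}
|S(p,q)-S(p,q')|\le l^{-3},\qquad|S(q,p)-S(q',p)|\le2^{-l}l^{-3}\qquad(p\le m).
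\end{equation}
By~\eqref{eq:col} and averaging over pairs, every subset of~$D_l$ with at least $2C+1$ elements contains distinct points $q,q'$ with
\begin{equation}\label{eq:pair}
|S(q,q')|+|S(q',q)|\le1.
\end{equation}
Remove such pairs from each class for as long as possible. Fewer than $2C+1$ points remain in each class. So for all $l\ge l_0$, say, we obtain at least $2^{l-2}$ disjoint pairs in~$D_l$ which satisfy \eqref{eq:class} and~\eqref{eq:pair}.

Let $E$ contain one point from each pair. Let $\pi$ interchange the two points of each pair and fix all other points, and let $W$ be the operator given by~(b). Put $U=(I-W)P_E$ and $S'=P_E(I-W)SU$. The entries of~$S'$ vanish outside $E\times E$, while
\[ S'(p,q)=S(p,q)-S(p,\pi(q))-S(\pi(p),q)+S(\pi(p),\pi(q))\qquad(p,q\in E). \]
By~\eqref{eq:pair}, $|S'(p,p)|\ge1$ for $p\in E$. Choose a diagonal contraction~$\Delta$ such that $\Delta S'$ has diagonal entries~$1$ on~$E$, and set $V=\Delta P_E(I-W)$.

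If $q\in E\cap D_l$, $p\in E$ and $p\le\sqrt l$, then $\pi(p)\le2\sqrt l$. So \eqref{eq:class} gives $|S'(p,q)|\le2l^{-3}$ and $|S'(q,p)|\le2^{1-l}l^{-3}$. Consequently the $l^{\text{th}}$ term of the series
\[ K=\sum_{l\ge1}\bigl(P_{[1,\sqrt l]}VSUP_{D_l}+P_{D_l}VSUP_{[1,\sqrt l]}\bigr) \]
has norm at most $2l^{-5/2}(\sigma(D_l)+1)$, and $K$ is compact. Subtracting $K$ from $VSU$ deletes the entries at $(p,q)$ and $(q,p)$ for $q\in D_l$ and $p\le\sqrt l$, and changes no others. This gives~(ii). It also gives~(iii), because $\sqrt l\ge c_{h+1}>\max B_h$ whenever $D_l\subseteq B_i$ and $i\ge h+2$.
\end{proof}

\section{Tsirelson's space}\label{sec:T}
\noindent
The space~$T$, in the form given by Figiel and Johnson~\cite{FJ}, is the completion of~$c_{00}$ in the norm which satisfies
\begin{equation}\label{eq:Tnorm}
\|x\|=\max\Bigl\{\|x\|_\infty,\ \frac12\sup\sum_{i=1}^k\|P_{E_i}x\|\Bigr\}.
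\end{equation}
Here the supremum is over all $E_1<\dots<E_k$ with $k\le\min E_1$. The space is reflexive, and its unit vector basis $(t_j)$ is normalized and $1$-unconditional. We require two known results about it. The first is from~\cite{CO} (see also \cite[Chapter~V]{CS} and~\cite{ChS}). The second is from~\cite{CJT} (see also \cite[Proposition~II.4]{CS}).

\begin{theorem}\label{thm:known}
There are constants $C_0,C_1\ge1$ with the following properties.
\begin{enumerate}
\item If $E_1,\dots,E_d$ are pairwise disjoint subsets of $[d,\infty)$, then $\sum_{s=1}^d\|P_{E_s}x\|\le C_0\|x\|$ for every $x\in T$.
\item If $J_1<\dots<J_k$ are finite intervals and $x_i,y_i\in T_{J_i}$ satisfy $\|y_i\|\le\|x_i\|$ for each~$i$, then $\|\sum_iy_i\|\le C_1\|\sum_ix_i\|$.
\end{enumerate}
\end{theorem}

Let $J_1<J_2<\cdots$ be finite intervals, and let $A_i=P_{J_i}A_iP_{J_i}$ be uniformly bounded operators. By~(ii), the series $\sum_iA_i$ converges strongly, and
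\begin{equation}\label{eq:blockdiag}
\Bigl\|\sum_iA_i\Bigr\|\le C_1\sup_i\|A_i\|.
\end{equation}
Iterating~\eqref{eq:Tnorm} gives $\sigma(F)\le2^k$ for $F\in\Sch_k$. In particular, by~\eqref{eq:S2},
\begin{equation}\label{eq:g}
\sigma([a,g(a)])\le9\qquad(a\in\N),\qquad\text{where } g(a)=2^{2^a}.
\end{equation}

\begin{lemma}\label{lem:sigma}
For $M,N\subseteq\N$, we have $M\preceq N$ if and only if
\begin{equation}\label{eq:prec}
\sup\{\sigma(M\cap J): J\text{ is a gap of }N\}<\infty.
\end{equation}
If $N$ is finite, this happens precisely when $M$ is finite.
\end{lemma}

\begin{proof}
The forward implication follows from the bound on $\sigma$ just noted. For the converse, \eqref{eq:Tnorm} and induction on $k\ge0$ show that
\[ \|x\|\le\|x\|_{\Sch_k}+2^{-k-1}\|x\|_1\qquad(x\in c_{00}). \]
Suppose that $1\notin F$ and $\sigma(F)\le2^k$. It follows that $\|x\|_1\le2^{k+1}\|x\|_{\Sch_k}$ for $x\in T_F$. By \cite[Lemma~2.3]{GL}, the union of $r$ successive maximal $\Sch_k$-sets supports a vector~$x$ with $\|x\|_1=r$ and $\|x\|_{\Sch_k}\le k+1$. Hence $\tau_k(F)\le m+1$, where $m=2^{k+1}(k+1)$. The union of two successive $\Sch_j$-sets not containing~$1$ belongs to~$\Sch_{j+1}$, so $F\in\Sch_{k+m}$. This proves the converse.

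The last statement follows from~\eqref{eq:prec}, because $T$ does not contain~$\ell_1$.
\end{proof}

We call $Q\in\B(T)$ \emph{$(J,C)$-simple} if $Q=P_JUVP_J$ for some integer $0\le d\le|J|$ and operators $V\colon T\to\ell_1^d$ and $U\colon\ell_1^d\to T$ with $\|V\|\le C$ and $\|U\|\le1$. This property is preserved when $J$ is enlarged. For example, $P_F$ is $(F,\sigma(F))$-simple for finite~$F$.

The first of the next two lemmas is a quantitative form of the local $\ell_1$-structure from~\cite{J,CO}. The second is an operator version of the subsequence arguments in~\cite{CJT}.

\begin{lemma}\label{lem:env}
Let $a\ge8$ be an integer, $J\subseteq(g(a),\infty)$ and $A\in\B(T)$. There are $(J,C_0)$-simple operators $Q$ and~$R$ such that
\[ \|(P_J-Q)AP_{[1,a]}\|\le\frac{(1+C_0)\|A\|}{a^2}\qquad\text{and}\qquad\|P_{[1,a]}A(P_J-R)\|\le\frac{(1+C_0)\|A\|}{a^2}. \]
\end{lemma}

\begin{proof}
We may suppose that $\|A\|=1$. Put $u_j=P_JAt_j$ for $j\le a$ and $u=\sum_{j\le a}|u_j|$, with moduli taken coordinatewise. Then $\|u\|\le a$. If $u=0$, take $Q=0$.

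Otherwise, each ratio $u_j/u$ takes values in the unit disc on the support of~$u$. The disc splits into at most $9a^8$ sets of diameter at most~$a^{-4}$. We can therefore partition the support of~$u$ into non-empty sets $E_1,\dots,E_d$, with $d\le(9a^8)^a\le g(a)$, on each of which every ratio oscillates by at most~$a^{-4}$. Let $v_s$ be the normalization of $P_{E_s}u$. Each $u_j$ then lies within $a^{-4}\|u\|\le a^{-3}$ of $\operatorname{span}\{v_1,\dots,v_d\}$.

Choose norm-one functionals $f_s$ supported in~$E_s$ with $\langle v_s,f_s\rangle=1$. Then
\[ Qx=\sum_{s=1}^d\langle x,f_s\rangle v_s \]
defines a projection onto this span, and $Q$ is $(J,C_0)$-simple by Theorem~\ref{thm:known}(i). Hence $\|u_j-Qu_j\|\le(1+C_0)a^{-3}$. Summing over $j\le a$ gives the first estimate.

For the second, make the same construction in~$T^*$, starting from $u_j=P_J^*A^*t_j^*$. Now let $f_s$ be the normalization of $P_{E_s}^*u$, and choose unit vectors $v_s\in T_{E_s}$ with $\langle v_s,f_s\rangle=1$. The same formula defines a $(J,C_0)$-simple operator~$R$, and $R^*$ is a projection onto $\operatorname{span}\{f_1,\dots,f_d\}$. Thus $\|u_j-R^*u_j\|\le(1+C_0)a^{-3}$, and we again sum over~$j$.
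\end{proof}

\begin{lemma}\label{lem:absorb}
Let $a_1<a_2<\cdots$ belong to $N\subseteq\N$, and put $a_0=0$ and $H_i=(a_{i-1},a_i]$. If $Q_i$ is $(H_i,C)$-simple for every $i\in\N$, then $Q=\sum_iQ_i$ factors through~$P_N$.
\end{lemma}

\begin{proof}
Set $i_0=0$, $i_1=1$ and $i_{k+1}=i_k+a_{i_k}$ for $k\ge1$. Let $G_k=(a_{i_k},a_{i_{k+1}}]$ for $k\ge0$. Then $G_0=H_1$. For $k\ge1$, the set $G_k$ is the union of $a_{i_k}$ of the intervals~$H_i$, all lying beyond~$a_{i_k}$. By~\eqref{eq:Tnorm}, taking the $\ell_1$-sum of the given factorizations shows that $QP_{G_k}$ is $(G_k,2C)$-simple.

The set $F_k=\{a_i:i_{k+1}<i\le i_{k+2}\}$ is contained in $N\cap G_{k+1}$ and belongs to~$\Sch_1$, so $\sigma(F_k)\le2$. It has $a_{i_{k+1}}\ge|G_k|$ elements. We can therefore write $QP_{G_k}=V_kP_NU_k$, where
\[ U_k=P_{F_k}U_kP_{G_k},\qquad V_k=P_{G_k}V_kP_{F_k},\qquad\|U_k\|\le2C,\qquad\|V_k\|\le2. \]
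Apply~\eqref{eq:blockdiag} to the intervals $G_k\cup G_{k+1}$, separately for even and odd~$k$. This shows that $U=\sum_kU_k$ and $V=\sum_kV_k$ are bounded. Since the sets~$F_k$ are disjoint, $Q=VP_NU$.
\end{proof}

In view of Lemma~\ref{lem:sigma}, the next result is a reformulation of \cite[Corollary~3.2]{BKL}. We give a direct proof for the sake of Remark~\ref{rem:higher}.

\begin{proposition}\label{prop:order}
Let $M,N\subseteq\N$, with $N$ infinite. The following are equivalent:
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $M\preceq N$;
\item $P_M$ factors through $P_N$;
\item $P_M\in\langle P_N\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
To see that (a) implies~(b), let $(a_i)$ enumerate~$N$ and apply Lemma~\ref{lem:absorb} with $Q_i=P_{M\cap H_i}$. Clearly (b) implies~(c).

Assume~(c), say $P_M=\sum_{s=1}^rV_sU_s$ with $U_s=P_NU_s$. Let $a<b$ be consecutive elements of~$N$ with $a\ge8$, and put $F=M\cap(g(a),b)$. Then
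\[ P_F=\sum_{s=1}^rP_FV_s\bigl(P_{[1,a]}+P_{[b,g(b)]}+P_{(g(b),\infty)}\bigr)U_sP_{[1,b]}P_F. \]
By Lemma~\ref{lem:env}, each of the operators $P_FV_sP_{[1,a]}$ and $P_{(g(b),\infty)}U_sP_{[1,b]}$ changes by $O(a^{-2})$ in norm when it is multiplied on the left by a suitable simple operator with constant~$C_0$. By~\eqref{eq:g}, $P_{[b,g(b)]}$ is simple with constant~$9$.

Hence, for large~$a$, the identity on~$T_F$ is within $1/2$ of an operator which factors through~$\ell_1$ with a constant independent of~$a$. By the Neumann series, the identity itself factors in this way. A theorem of Lindenstrauss and Pe{\l}czy\'nski \cite[Theorem~4.2 and its proof]{LP} says that if the identity on a space with a normalized, $1$-unconditional basis factors through~$\ell_1$ with constant~$\lambda$, then the basis is equivalent to the $\ell_1$-basis with a constant depending only on~$\lambda$. So $\sigma(F)$ is bounded independently of~$a$. Since $\sigma(M\cap(a,b))\le\sigma(F)+9$, condition~\eqref{eq:prec} holds.
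\end{proof}

We come to the two main steps. The first says that an operator is close to $\langle P_N\rangle$ when its compressions to the gaps of~$N$ are small.

\begin{proposition}\label{prop:upper}
Let $\mathscr I$ be a non-zero closed ideal of~$\B(T)$, and let $N\in\Sigma(\mathscr I)$. Then
\[ \dist(S,\mathscr I)\le C_T\,\nu_N(S)\qquad(S\in\B(T)),\qquad\text{where } C_T=C_1(1+C_0)^2. \]
\end{proposition}

\begin{proof}
If $N\subseteq[1,m]$, then $S$ differs by a finite-rank operator from $P_{(m,\infty)}SP_{(m,\infty)}$, whose norm is at most~$\nu_N(S)$.

Suppose that $N$ is infinite. Choose $a_1\in N$ with $a_1\ge8$, and let $a_{i+1}$ be the least element of~$N$ beyond~$g(a_i)$. Then $J_i=(g(a_i),a_{i+1})$ is a gap of~$N$. Let $Q_i$ and~$R_i$ be given by Lemma~\ref{lem:env} for $a_i$, $J_i$ and~$S$. Set
\[ Q_i'=P_{J_i}-Q_i,\qquad R_i'=P_{J_i}-R_i,\qquad Q'=\sum_iQ_i',\qquad R'=\sum_iR_i'. \]
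By~\eqref{eq:g}, $\sigma((a_i,a_{i+1}]\setminus J_i)\le10$. Lemma~\ref{lem:absorb} therefore applies to each of the operators $I-\sum_iP_{J_i}$, $\sum_iQ_i$ and $\sum_iR_i$. Hence $I-Q'$ and $I-R'$ belong to~$\mathscr I$, and so does $S-Q'SR'$.

Separating the diagonal blocks of $Q'SR'$ from those below and above the diagonal, we obtain
\begin{equation}\label{eq:split}
Q'SR'=\sum_iQ_i'SR_i'+\sum_i\bigl(Q_i'SP_{[1,a_i]}R'+Q'P_{[1,a_i]}SR_i'\bigr).
\end{equation}
To justify this, note that the first series converges strongly by~\eqref{eq:blockdiag}, and its sum has norm at most $C_T\nu_N(S)$. The terms of the second series have finite rank, and norm $O(a_i^{-2})$ by Lemma~\ref{lem:env}, so it converges to a compact operator. Finally, the two sides have the same matrix, because $P_{[1,a_i]}R'=\sum_{h<i}R_h'$ and $Q'P_{[1,a_i]}=\sum_{h<i}Q_h'$.

Thus $S$ is congruent modulo~$\mathscr I$ to the first sum in~\eqref{eq:split}, and the estimate follows.
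\end{proof}

The second step extracts a basis projection from large compressions.

\begin{proposition}\label{prop:lower}
Let $N=\{n_1<n_2<\cdots\}$ be infinite, and put $n_0=0$ and $H_i=(n_{i-1},n_i]$. If $S\in\B(T)$ satisfies $\inf_i\|P_{H_i}SP_{H_i}\|>0$, then $P_N$ factors through~$S$.
\end{proposition}

\begin{proof}
Choose unit vectors~$x_i$ and norm-one functionals~$f_i$, both supported in~$H_i$, such that $\inf_i|\langle Sx_i,f_i\rangle|>0$. By~\eqref{eq:blockdiag}, the formulas
\[ U_0t_{n_i}=x_i\qquad\text{and}\qquad V_0x=\sum_i\langle x,f_i\rangle t_{n_i} \]
define operators $U_0\colon T_N\to T$ and $V_0\colon T\to T_N$. The operator $S_0=V_0SU_0$ has large diagonal with respect to the basis $b_i=t_{n_i}$ of~$T_N$.

This basis satisfies the hypotheses of Lemma~\ref{lem:pair}. Indeed, $N(D_l)\in\Sch_1$, which gives~(a). It also shows that every permutation of the basis of $T_{N(D_l)}$ has norm at most~$2$, so (b) follows from~\eqref{eq:blockdiag}.

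Let $E$ and $R=VS_0U-K$ be as in that lemma. For all $i\ge i_0$, say, choose $p_i\in E\cap B_{2i}$, and put $M=\{n_{p_i}:i\ge i_0\}$. Then $P_MR$ is the identity on~$T_M$. As $K$ is compact, we can take $i_0$ so large that $\|P_MK\|<1$. Then $P_MVS_0U$ restricts to an invertible operator on~$T_M$, so $P_M$ factors through~$S$.

A gap of~$M$ beyond $\min M$ meets~$N$ inside a set of the form $N(B_{2i}\cup B_{2i+1}\cup B_{2i+2})$. This set is a union of six $\Sch_2$-sets, so its $\sigma$-value is at most~$24$. Hence $N\preceq M$, and $P_N$ factors through~$P_M$ by Proposition~\ref{prop:order}.
\end{proof}

\begin{proof}[Proof of Theorem~{\normalfont\ref{thm:T}}]
Given $S\in\B(T)$ and $\varepsilon>0$, put $n_0=0$. Recursively, let $n_i$ be the least $n>n_{i-1}$ such that
\[ \|P_{(n_{i-1},n]}SP_{(n_{i-1},n]}\|>\varepsilon, \]
and stop if there is no such~$n$. Let $N(S,\varepsilon)$ be the set of the numbers $n_1,n_2,\dots$ obtained. Their minimality gives
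\begin{equation}\label{eq:greedy1}
\nu_{N(S,\varepsilon)}(S)\le\varepsilon.
\end{equation}
Let $\mathscr I$ be a non-zero closed ideal. We claim that
\begin{equation}\label{eq:greedy2}
N(S,\varepsilon)\in\Sigma(\mathscr I)\qquad\text{whenever }\varepsilon>\dist(S,\mathscr I).
\end{equation}
This is clear if $N(S,\varepsilon)$ is finite. Otherwise take $S'\in\mathscr I$ with $\|S-S'\|<\varepsilon$. The compression of~$S'$ to each interval $(n_{i-1},n_i]$ has norm at least $\varepsilon-\|S-S'\|$. So $P_{N(S,\varepsilon)}$ factors through~$S'$ by Proposition~\ref{prop:lower}, which proves the claim.

Now \eqref{eq:greedy1} and~\eqref{eq:greedy2} give the first inequality in~(iii), and Proposition~\ref{prop:upper} gives the second. It follows that, for non-zero closed ideals, $\mathscr I\subseteq\mathscr J$ if and only if $\Sigma(\mathscr I)\subseteq\Sigma(\mathscr J)$.

The family $\Sigma(\mathscr I)$ is closed under finite unions because $P_{M\cup N}=P_M+P_N-P_MP_N$. It is saturated by Proposition~\ref{prop:order} and the last part of Lemma~\ref{lem:sigma}.

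Conversely, let $\mathcal I$ be saturated. It contains every finite set, so the closure~$\mathscr I$ of the directed union $\bigcup_{N\in\mathcal I}\langle P_N\rangle$ is a non-zero closed ideal, and $\mathcal I\subseteq\Sigma(\mathscr I)$. If $P_M\in\mathscr I$, then $P_M\in\langle P_N\rangle$ for some $N\in\mathcal I$. The same two results give $M\preceq N$, so $M\in\mathcal I$. Thus $\Sigma(\mathscr I)=\mathcal I$. This proves~(i), and the form of~$\mathscr I$ proves~(ii).
\end{proof}

\begin{proof}[Proof of Lemma~{\normalfont\ref{lem:key}} for $X=T$]
Finite sets are thin. So Proposition~\ref{prop:order} shows that $I\in\langle P_N\rangle$ if and only if $N$ is not thin. If $S$ has large diagonal on an infinite set~$N$, then $P_N\in\langle S\rangle$ by Proposition~\ref{prop:lower}. Both parts follow.
\end{proof}

\begin{proof}[Proof of Corollary~{\normalfont\ref{cor:T}}]
(i). It suffices to consider non-zero closed ideals $\mathscr I$, $\mathscr J$ and~$\mathscr L$. Let $S\in\mathscr J$ and $\varepsilon>\dist(S,\mathscr I)$. By~\eqref{eq:greedy2}, $N(S,\varepsilon)\in\Sigma(\mathscr I\cap\mathscr J)$, and therefore $\dist(S,\mathscr I\cap\mathscr J)\le C_T\varepsilon$. The natural map $\mathscr J/(\mathscr I\cap\mathscr J)\to\B(T)/\mathscr I$ is thus bounded below, so $\mathscr I+\mathscr J$ is closed.

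If $P_N=S+S'\in\mathscr L$ with $S\in\mathscr I$ and $S'\in\mathscr J$, then $P_N=P_NS+P_NS'$. Hence $\mathscr L\cap(\mathscr I+\mathscr J)$ and $(\mathscr L\cap\mathscr I)+(\mathscr L\cap\mathscr J)$ contain the same basis projections, and they are equal.

(ii). The case $\mathscr I=\{0\}$ is standard. In general, the Jacobson radical of $\B(T)/\mathscr I$ is closed and has no non-zero idempotents. So its preimage contains the same basis projections as~$\mathscr I$, and Theorem~\ref{thm:T}(i) applies.

(iii). Partition $\N$ into intervals $H_1<H_2<\cdots$ with $H_i\notin\Sch_i$. For a free ultrafilter~$\mathcal U$ on~$\N$, the sets $\bigcup_{i\notin D}H_i$ with $D\in\mathcal U$ form a thin system. The systems of two distinct ultrafilters contain complementary sets, so no thin system includes both. Theorem~\ref{thm:max} therefore gives $2^{\mathfrak c}$ maximal ideals. There are no more, because $|\B(T)|=\mathfrak c$.

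Let $\mathscr M$ be maximal, $S\notin\mathscr M$ and $0<\varepsilon<\dist(S,\mathscr M)/C_T$. Then $N=N(S,\varepsilon)$ does not belong to $\Sigma(\mathscr M)$. In particular $N$ is infinite, and $P_N$ factors through~$S$. Since $\Sigma(\mathscr M)$ is a maximal thin system, it contains a set~$M$ such that $M\cup N$ is not thin. Then $I$ factors through $P_{M\cup N}$, and $P_{M\cup N}-P_N\in\mathscr M$.

(iv). Let $P$ be a projection onto~$Y$. Take $\varepsilon>0$ with $C_T\varepsilon\|P\|<1$, and put $N=N(P,\varepsilon)$. By Proposition~\ref{prop:upper}, there is $A\in\langle P_{N\cup\{1\}}\rangle$ with $\|P\|\,\|P-A\|<1$. Then $PA$ restricts to an invertible operator on~$Y$. So $N$ is infinite, $A\in\langle P_N\rangle$, and $Y$ is isomorphic to a complemented subspace of a finite power of~$T_N$. This power is isomorphic to~$T_N$, because $T_N\cong T_N\oplus T_N$ (see \cite[after Proposition~I.12]{CS}).

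On the other hand, $P_N$ factors through~$P$ by Proposition~\ref{prop:lower}, so $T_N$ is isomorphic to a complemented subspace of~$Y$. Pe{\l}czy\'nski's decomposition method gives the last statement.
\end{proof}

\begin{remark}\label{rem:higher}
Let $1\le\xi<\omega_1$, and let $T_\xi=T[\Sch_\xi,\frac12]$ be the Tsirelson space of order~$\xi$, defined as in~\cite{ChS}. Theorem~\ref{thm:T} holds for~$T_\xi$, provided that $\preceq$ is defined by~\eqref{eq:prec} with $\sigma$ computed in~$T_\xi$. Indeed, with this definition the proof uses only reflexivity, the lower estimate contained in~\eqref{eq:Tnorm}, and Theorem~\ref{thm:known}. The lower estimate holds because $\Sch_1\subseteq\Sch_\xi$. Theorem~\ref{thm:known}(i) for~$T_\xi$ follows from the main theorem of~\cite{ChS}. Reflexivity and Theorem~\ref{thm:known}(ii) are in \cite[Proposition~3]{OSZ}.
\end{remark}

\section{The Schreier spaces of order at least two}\label{sec:S}
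\noindent
In this section $X=X[\Sch_n]$ for an integer $n\ge2$, and $(e_j)$ is its unit vector basis. Thus $\sigma(D_l)=1$ and $\sigma(B_i)\le2$. We use two combinatorial facts:
\begin{gather}
\tau_n(F)\le3\quad\text{whenever }2F\in\Sch_n;\label{eq:double}\\
\text{the union of $k$ disjoint $\Sch_{n-1}$-sets contained in $[k,\infty)$ belongs to $\Sch_n$.}\label{eq:mod}
\end{gather}
The first is \cite[Corollary~4.9]{BKL}. The second is the equality of the Schreier families with their modified versions; see~\cite{ADKM} or \cite[Section~3]{ChS}.

\begin{lemma}\label{lem:density}
Let $N\subseteq\N$. If $N$ is not thin, then $(e_j)_{j\in N}$ is equivalent to $(e_j)_{j\in\N}$, so that $I$ factors through~$P_N$. If $N$ is thin, then $\langle P_N\rangle\ne\B(X)$.
\end{lemma}

\begin{proof}
We may suppose that $N=\{n_1<n_2<\cdots\}$ is infinite. It is thin exactly when $n_j/j$ is unbounded. Put
\[ d=\sup\{\tau_n(F):N(F)\in\Sch_n\}. \]
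By spreading and the definition of~$d$,
\[ \Bigl\|\sum_j\alpha_je_j\Bigr\|\le\Bigl\|\sum_j\alpha_je_{n_j}\Bigr\|\le d\,\Bigl\|\sum_j\alpha_je_j\Bigr\|\qquad((\alpha_j)\in c_{00}). \]
If $n_j\le2^kj$ for all~$j$, then $N(F)\in\Sch_n$ implies $2^kF\in\Sch_n$. So $d\le3^k$ by~\eqref{eq:double}, which proves the first statement.

By \cite[Proposition~4.12]{BKL}, which rests on~\cite{GL}, $d$ is finite whenever $I\in\langle P_N\rangle$. It therefore suffices to prove the following when $n_j/j$ is unbounded: for all $r,k,m\in\N$, there is a finite set $F\subseteq[m,\infty)$ with $N(F)\in\Sch_r$ and $\tau_r(F)\ge k$.

For $r=1$, take $F=[j,2^kj)$, where $j\ge m$ and $n_j\ge2^kj$. Assuming the statement for~$r$, choose non-empty sets $F_1<\dots<F_k$ with
\[ \min F_1\ge\max\{k,m\},\qquad N(F_i)\in\Sch_r,\qquad\tau_r(F_{i+1})>\max F_i. \]
Their union~$F$ satisfies $N(F)\in\Sch_{r+1}$. An $\Sch_{r+1}$-set containing $\max F_i$ cannot contain all of~$F_{i+1}$. So when $F$ is split into successive $\Sch_{r+1}$-sets, the points $\max F_i$ lie in different pieces. Hence $\tau_{r+1}(F)\ge k$.
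\end{proof}

Lemma~\ref{lem:density} shows that we can no longer keep just one coordinate from every second block~$B_i$, as we did for~$T$. Instead we shall divide the coordinates into finitely many classes. The following paving lemma for the $\ell_1$-norm is known; the Perron--Frobenius argument below is the one used for majority colourings in~\cite{GKP}.

\begin{lemma}\label{lem:pave}
Let $(a_{pq})$ be a finite square matrix with non-negative entries and column sums less than~$C$, and let $r\in\N$. The index set can be divided into $r$ classes such that
\[ \sum_{p\sim q,\ p\ne q}a_{pq}\le\frac{2C}{r}\qquad\text{for every }q, \]
where $p\sim q$ means that $p$ and $q$ are in the same class.
\end{lemma}

\begin{proof}
After increasing the entries, we may suppose that they are positive and that every column sum equals~$C$. The Perron--Frobenius theorem gives numbers $w_p>0$ with $\sum_pa_{qp}w_p=Cw_q$ for all~$q$. Choose a division which minimizes the sum of $a_{pq}w_q$ over all pairs $p\ne q$ with $p\sim q$.

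Fix $q$, and for each class form the sum of $a_{pq}w_q+a_{qp}w_p$ over its elements $p\ne q$. These $r$ numbers add up to at most~$2Cw_q$. The number belonging to the class of~$q$ is the smallest, since otherwise we could improve the division by moving~$q$. It is therefore at most $2Cw_q/r$.
\end{proof}

There is no analogue of~\eqref{eq:blockdiag} in~$X$, so a block-diagonal operator with small $\ell_1$-norm need not have small norm. The next result is a substitute, and it is the main step of this section.

\begin{proposition}\label{prop:resolvent}
Suppose that $A\in\B(X)$ commutes with every $P_{B_i}$ and that $\|Ae_q\|_1\le1/40$ for every $q\in\N$. Then $I-A$ is invertible.
\end{proposition}

\begin{proof}
For a finite, non-empty interval~$\Gamma$, put $B_\Gamma=\bigcup_{i\in\Gamma}B_i$ and $x_\Gamma=P_{B_\Gamma}x$. Since $\|Ax\|_1\le\|x\|_1/40$, the operator $I-A$ is invertible on the finite-dimensional space~$X_{B_\Gamma}$. Let $\beta(\Gamma)$ and $\gamma(\Gamma)$ be the norms of $A$ and $(I-A)^{-1}$ on this space. Set $\eta=1/(20\|A\|+20)$, and choose $i_*$ such that $c_i/c_{i+1}\le\eta$ for $i\ge i_*$.

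\smallskip\noindent\emph{Claim.} If $\Gamma\subseteq[i_*,\infty)$ and $\gamma(\Gamma)\ge40$, then $\Gamma$ contains an interval~$\Gamma'$ with
\[ \gamma(\Gamma')\ge\frac{\gamma(\Gamma)}4\qquad\text{and}\qquad\beta(\Gamma')\le\beta(\Gamma)-\frac1{10}. \]

The claim implies the proposition. Take an integer $r>10\|A\|$. If $\gamma(\Gamma)\ge40\cdot4^r$ for some $\Gamma\subseteq[i_*,\infty)$, then $r$ applications of the claim produce an interval on which $\beta$ is negative. So $\gamma$ is bounded on the intervals contained in $[i_*,\infty)$. Only finitely many blocks precede these, and hence $(I-A)^{-1}$ is bounded on~$c_{00}$.

\smallskip\noindent\emph{Choice of $\Gamma'$.} Put $\delta=1/\gamma(\Gamma)\le1/40$. Choose a unit vector $x\in X_{B_\Gamma}$ such that $y=(I-A)x$ has norm~$\delta$. For every~$i$,
\begin{equation}\label{eq:smallblocks}
\|P_{B_i}x\|_1\le2\|P_{B_i}y\|_1\le4\delta\le\frac1{10}.
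\end{equation}
Take an $\Sch_n$-set $F\subseteq B_\Gamma$ with $\|P_Fx\|_1=1$. Let $k=\min F$, say $k\in B_h$. Let $j$ be the least index with $\|P_Fx_{[h,j]}\|_1\ge1/2$, and set
\[ \Gamma'=[h+2,j]\qquad\text{and}\qquad\Gamma''=\Gamma\cap[j+2,\infty). \]
By~\eqref{eq:smallblocks}, both $\|P_Fx_{\Gamma'}\|_1$ and $\|P_Fx_{\Gamma''}\|_1$ are at least~$1/4$. Since $(I-A)x_{\Gamma'}=y_{\Gamma'}$ has norm at most~$\delta$, we obtain $\gamma(\Gamma')\ge\gamma(\Gamma)/4$.

\smallskip\noindent\emph{A flat vector with large image.} Starting from $x_{\Gamma''}$, delete the coordinates in an $\Sch_{n-1}$-subset of the current support which carries the largest possible $\ell_1$-mass. Do this $c_{j+2}$ times. We obtain $x_{\Gamma''}=w+v$, where $w$ is the deleted part. By~\eqref{eq:mod}, the support of~$w$ belongs to~$\Sch_n$, so $\|w\|_1\le1$. Each deletion removed mass at least $\|v\|_{\Sch_{n-1}}$, and hence
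\begin{equation}\label{eq:flat}
\|v\|\le1\qquad\text{and}\qquad\|v\|_{\Sch_{n-1}}\le\frac1{c_{j+2}}.
\end{equation}
Put $F''=F\cap B_{\Gamma''}$. From $Av=x_{\Gamma''}-y_{\Gamma''}-Aw$, we get
\begin{equation}\label{eq:image}
\|P_{F''}Av\|_1\ge\frac14-\frac1{40}-\frac1{40}=\frac15.
\end{equation}

\smallskip\noindent\emph{The norm of $A$ drops on $\Gamma'$.} Choose a unit vector $u\in X_{B_{\Gamma'}}$ and a non-empty $\Sch_n$-set $G\subseteq B_{\Gamma'}$ with $\|P_GAu\|_1=\beta(\Gamma')$. An $\Sch_n$-set which meets the support of~$u$ is a union of fewer than $c_{j+1}$ sets from~$\Sch_{n-1}$. So \eqref{eq:flat} gives $\|u+v\|\le1+\eta$.

Let $m=\min G$. Then $k/m\le c_{h+1}/c_{h+2}\le\eta$. Write $G$ as the union of $m$ successive $\Sch_{n-1}$-sets, some possibly empty. Discard the $k$ of them on which $Au$ has the smallest $\ell_1$-mass, and call the remaining union~$G'$. Then $\|P_{G'}Au\|_1\ge(1-\eta)\beta(\Gamma')$.

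The set $F''$ lies beyond~$G$ and is a union of at most $k$ successive $\Sch_{n-1}$-sets. Therefore $G'\cup F''\in\Sch_n$. Since $Au\in X_{B_{\Gamma'}}$ and $Av\in X_{B_{\Gamma''}}$, \eqref{eq:image} now gives
\[ (1-\eta)\beta(\Gamma')+\frac15\le\|A(u+v)\|\le(1+\eta)\beta(\Gamma). \]
Thus $\beta(\Gamma')\le\beta(\Gamma)+2\eta\|A\|-1/5\le\beta(\Gamma)-1/10$, and the claim is proved.
\end{proof}

\begin{proof}[Proof of Lemma~{\normalfont\ref{lem:key}} for {$X=X[\Sch_n]$}, $n\ge2$]
Part~(i) is contained in Lemma~\ref{lem:density}. By the same lemma, it suffices to prove~(ii) for $N=\N$: otherwise compress $S$ to~$X_N$ and transfer the result to~$X$ through the equivalence of the bases.

We first check hypothesis~(b) of Lemma~\ref{lem:pair}. Suppose that $\pi$ leaves every~$D_l$ invariant. Then $2\pi^{-1}(j)>j$ for all~$j$, so $2\pi^{-1}(F)$ is a spread of~$F$. By~\eqref{eq:double}, $\tau_n(\pi^{-1}(F))\le3$ for $F\in\Sch_n$. Hence $\pi$ induces an operator of norm at most~$3$.

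Let $E$ and~$R$ be given by Lemma~\ref{lem:pair}; note that $R\in\overline{\langle S\rangle}$. For every~$i$, the matrix $(|R(p,q)|)_{p,q\in E\cap B_i}$ has column sums less than $C=2\|R\|+1$. Fix an integer $r\ge80C$, and divide each set $E\cap B_i$ into classes $E_{i,1},\dots,E_{i,r}$ as in Lemma~\ref{lem:pave}. Then $E$ is the disjoint union of the $2r$ sets
\[ \bigcup_{i\text{ even}}E_{i,s}\qquad\text{and}\qquad\bigcup_{i\text{ odd}}E_{i,s}\qquad(1\le s\le r). \]
Let $L$ be one of them, and put $A=P_L-P_LRP_L$. By Lemma~\ref{lem:pair}(iii), $A$ commutes with every~$P_{B_i}$. By Lemma~\ref{lem:pair}(ii), its diagonal vanishes, so $\|Ae_q\|_1\le2C/r\le1/40$ for all~$q$. Proposition~\ref{prop:resolvent} gives
\[ P_L=(I-A)^{-1}P_LRP_L\in\overline{\langle S\rangle}. \]
Summing over~$L$, we obtain $P_E\in\overline{\langle S\rangle}$. The set~$E$ is not thin by Lemma~\ref{lem:pair}(i). So Lemma~\ref{lem:density} shows that $I\in\overline{\langle S\rangle}$, and therefore $\langle S\rangle=\B(X)$.
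\end{proof}

\section{Two open questions}\label{sec:Q}
\noindent
Does Theorem~\ref{thm:max} hold for $X[\Sch_1]$? Lemmas~\ref{lem:pair} and~\ref{lem:density} remain valid for this space. It would therefore suffice to show that no proper ideal contains an operator with large diagonal on~$\N$. Our proof does not apply, because the numbers $\sigma(B_i)$ are unbounded in~$X[\Sch_1]$.

Can the hypothesis $Y\cong Y\oplus Y$ be removed from Corollary~\ref{cor:T}(iv)? In other words, is every infinite-dimensional complemented subspace of~$T$ isomorphic to $T_N$ for some~$N$?

\end{document}
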